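\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,url}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathscr L}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The unsmoothed first moment of quadratic $L$-functions]{Summation formulas and the unsmoothed first moment of quadratic Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the error term in the sum of $L(1/2,\chi_d)$ over fundamental discriminants up to $X$ is $O(X^{3/8+\eps}+X^{\Theta/2+\eps})$, where $\Theta$ is the supremum of the real parts of the zeros of $\zeta(s)$. Whatever the value of $\Theta$, this improves the exponent $19/32$ obtained by Goldfeld and Hoffstein in 1985. We also prove an unconditional asymptotic formula in every interval of length $X^{3/8+\eps}$. Our proof combines a twisted summation formula for Zagier's $L$-series with a Farey dissection in the manner of Jutila.
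\end{abstract}

\maketitle

\section{Introduction}
In this paper, we use summation formulas of half-integral weight to study sums of central values of quadratic Dirichlet $L$-functions with a sharp cutoff. The formulas and the method are described in Section \ref{intro2}. We first explain the problem that they are designed for.

\subsection{Motivating problem: the first moment}
Fix a sign $\delta\in\{\pm1\}$. Throughout, $d$ in $\chi_d=\leg d\cdot$ denotes a fundamental discriminant, and we allow $d=1$. Jutila \cite{J2} proved that
\begin{equation}\label{moment}
S(X):=\sum_{0<\delta d\le X}L(\tfrac12,\chi_d)=C_1X\log X+C_2X+E(X),\qquad C_1=\frac14\prod_p\Big(1-\frac2{p^2}+\frac1{p^3}\Big),
\end{equation}
with a constant $C_2=C_2(\delta)$ and $E(X)\ll X^{3/4+\eps}$; see also Vinogradov and Takhtadzhyan \cite{VT}. Using Eisenstein series of half-integral weight, Goldfeld and Hoffstein \cite{GH} obtained
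$$E(X)\ll X^{19/32+\eps}.$$
To our knowledge this bound has not been improved. The moment conjectures of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predict $E(X)\ll X^{1/2+\eps}$. Goldfeld and Hoffstein observed that an exponent below $1/2$ is likely to require a much wider zero-free region for $\zeta(s)$, as it does when one counts squarefree integers.

More is known when the sum carries a smooth weight. Young \cite{Yo} obtained the exponent $1/2$ for the discriminants $8d$, and notes that this is essentially implicit in \cite{GH}. Under GRH, Gao and Zhao \cite{GZ} reached $1/4$ for a smoothed family that includes imprimitive characters. Under the Riemann and generalized Lindel\"of hypotheses, \v Cech has separated a secondary term in the first moment, as reported in \cite{Ho}.

We treat the unsmoothed sum \eqref{moment}. Let $\Theta\in[1/2,1]$ be the supremum of the real parts of the zeros of $\zeta(s)$. Theorems \ref{main} and \ref{short} below state the following.

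\begin{theorem*}
For every $\eps>0$ we have
$$E(X)\ll X^{3/8+\eps}+X^{\Theta/2+\eps}.$$
Moreover, for $1\le H\le X$ we have
$$E(X+H)-E(X)\ll X^{\eps}\big(X^{3/8}+H^{1/2}\big).$$
\end{theorem*}

The trivial bound $\Theta\le1$ already gives the predicted estimate $E(X)\ll X^{1/2+\eps}$. The bound $\Theta\le7/8$ of the recent preprint \cite{OAI} gives $E(X)\ll X^{7/16+\eps}$. The Riemann hypothesis, of which a proof has been announced in \cite{Al}, gives $E(X)\ll X^{3/8+\eps}$. Neither of these works is used in our proofs, and we assume nothing about the zeros of $L(s,\chi_d)$. The second estimate does not involve $\Theta$. It gives an asymptotic formula for the first moment, and hence a $d$ with $L(1/2,\chi_d)>0$, in every interval $(X,X+X^{3/8+\eps}]$ with $X$ large. We do not claim that $3/8$ is best possible.

\subsection{Summation formulas for Zagier's $L$-series}\label{intro2}
Zagier \cite{Za} extended $L(s,\chi_d)$ to a series $\LL_n(s)$ attached to an arbitrary discriminant $n$. The values $\lambda(n):=\LL_n(1/2)$ are Fourier coefficients of a non-holomorphic Eisenstein series of weight $1/2$. A sieve (Lemma \ref{sieve}) expresses $S(X)$ through the sums of $\lambda(n)\leg n\ell$ over $0<\delta n\le X/(\ell m)^2$, where $\ell$ is squarefree and $m\ge1$. For these sums Theorem \ref{vor} gives a Bessel expansion in which the twist turns into a Ramanujan sum. Formulas of this kind with additive twists are due to Blomer and Corbett \cite{BC} and to Balkanova and Frolenkov \cite{BF}. We derive ours directly, in the language of automorphic distributions of Miller and Schmid \cite{MS}.

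As in the work of Chamizo and Iwaniec on the sphere problem \cite{CI}, we split the sharp cutoff into a smooth sum and a short sum. For $\ell=m=1$ the short sum has length $X^{1/4}$, and even the Weyl bound $\lambda(n)\ll |n|^{1/6+\eps}$ estimates it only by $X^{5/12+\eps}$. We find cancellation in it by Jutila's method \cite{J3} of applying a different modular transformation on each Farey arc; see \cite{EK} for short sums of cusp form coefficients. The main new point is Proposition \ref{farey}, which does this for all the sieve variables at once, so that the sieve costs nothing in the exponent. Large sieve variables are handled by mean values on the critical line, following the approach of Montgomery and Vaughan \cite{MV} to squarefree numbers.

Section \ref{prelim} collects the analytic tools. In Section \ref{zagier} we describe Zagier's series and their modularity. Section \ref{sumsec} contains the summation formula and the mean value estimates that follow from it. In Section \ref{sharp} we pass to sharp cutoffs, and in Section \ref{appl} we deduce the theorem above.

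\section{Analytic preliminaries and the Bessel kernels}\label{prelim}
\subsection{Preliminaries}
Throughout, $X$ is large and all size parameters are at most a fixed power of $X$. We write $A\lesssim B$ if $A\ll_\eps X^\eps B$ for every $\eps>0$. A quantity is \emph{negligible} if it is $O_A(X^{-A})$ for every $A$, and we omit such terms. We write $n\sim N$ for $N\le n<2N$, and
$$e(x)=e^{2\pi ix},\qquad \check\phi(\xi)=\int_\R\phi(x)e(\xi x)\,dx,\qquad \widetilde W(s)=\int_0^\infty W(y)y^{s-1}dy.$$
The letter $\ell$ always denotes a positive squarefree integer. We fix a smooth $V\ge0$ supported in $[1/2,2]$ with $\sum_{i\ge0}V(y/2^i)=1$ for $y\ge1$.

We will use Heath-Brown's large sieve and the mean value theorem for Dirichlet polynomials.

\begin{proposition}[{\cite[Corollary 2]{HB}, \cite[Theorem 9.1]{IK}}]
For complex $a_n$ and $L,N,T\ge1$,
\begin{align}
\sum_{\ell\le L}\Big|\sum_{n\le N}a_n\leg n\ell\Big|^2&\ll(LN)^\eps(L+N)\sum_{n_1n_2=\square}|a_{n_1}a_{n_2}|,\label{LS}\\
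\int_{-T}^T\Big|\sum_{n\le N}a_nn^{-it}\Big|^2dt&\ll(T+N)\sum_{n\le N}|a_n|^2.\label{MVT}
\end{align}
\end{proposition}
In \cite{HB} the variable $\ell$ is odd; for even $\ell$ one absorbs $\leg n2$ into $a_n$. By quadratic reciprocity, \eqref{LS} also holds with $\leg\ell n$ in place of $\leg n\ell$.

\begin{proposition}[Jutila \cite{J1,J2}]
For $Q,T\ge1$,
\begin{equation}\label{second}
\sum_{|d|\le Q}|L(\tfrac12,\chi_d)|^2\ll Q^{1+\eps},\qquad \sum_{|d|\le Q}\int_{-T}^T|L(\tfrac12+it,\chi_d)|^2dt\ll(QT)^{1+\eps}.
\end{equation}
\end{proposition}
These bounds also follow from the approximate functional equation, using \eqref{LS} if $Q\ge T$ and \eqref{MVT} otherwise. We need van der Corput's test \cite[Theorem 5.9]{Ti} as well: if $A\ge1$ and $f$ is real with $|f''|\asymp A/N^2$ on an interval $I$ of length $O(N)$, then
\begin{equation}\label{vdc}
\sum_{n\in I}e(f(n))\ll A^{1/2}+NA^{-1/2}.
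\end{equation}

Our sieve weights $\alpha(\ell,m)\ll m^\eps$ and their Dirichlet polynomials are defined by
$$\sum_{m\ge1}\frac{\alpha(\ell,m)}{m^s}=\prod_{p\nmid\ell}(1-p^{-s})^2,\qquad \M_\ell(t):=\frac1M\sum_m\alpha(\ell,m)V\Big(\frac mM\Big)m^{-2it}.$$

\begin{lemma}\label{moebius}
We have $\sum_{m\le x}\alpha(\ell,m)\ll\ell^\eps x^{\Theta+\eps}$. Further, let $M,T\ge1$ and $\nu(\sigma)=(2\sigma-1)/(2-\sigma)$. The set of $t$ with $1+|t|\sim T$ is a union of $O(\log X)$ sets $\mathcal T_\sigma$, with $1/2\le\sigma\le\Theta$, such that $\mathcal T_\sigma$ has measure $\lesssim T^{1-\nu(\sigma)}$ and $\M_\ell(t)\lesssim M^{\sigma-1}$ for all $\ell$ and all $t\in\mathcal T_\sigma$.
\end{lemma}
\begin{proof}
The generating series is $\zeta(s)^{-2}$ times a factor that is $O(\ell^\eps)$ for $\Re s\ge1/2$. The first bound therefore follows as for the M\"obius function \cite[\S14.25]{Ti}. Let $\sigma(t)$ be the maximum of $1/2$ and the real parts of the zeros $\rho$ with $|\Im\rho-2t|\le X^\eps$. Littlewood's argument \cite[\S14.2]{Ti} gives $\zeta(s+2it)^{-1}\lesssim1$ for $\Re s\ge\sigma(t)+\eps$ and $|\Im s|\le X^\eps/2$. Since $\widetilde V$ decays rapidly, Mellin inversion and a shift of contour give $\M_\ell(t)\lesssim M^{\sigma(t)-1}$. Sort $\sigma(t)$ into intervals of length $1/\log X$. The bound for the measure is then Ingham's estimate $N(\sigma,T)\ll T^{3(1-\sigma)/(2-\sigma)}\log^5T$ \cite[Theorem 9.19(B)]{Ti}.
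\end{proof}

\subsection{The kernels}
Put
$$\B_+(x):=\frac\pi2\big(\delta J_0(x)-Y_0(x)\big),\qquad \B_-(x):=K_0(x).$$
By the usual asymptotic expansions, for $x\gg1$ each of these has the form
\begin{equation}\label{asym}
e^{ix}b_1(x)+e^{-ix}b_2(x),\qquad b_1^{(j)}(x),\ b_2^{(j)}(x)\ll_jx^{-1/2-j}.
\end{equation}
For $0<\Re s<1/4$, the Mellin transforms of $\B_\pm(2\pi\sqrt x)$ are
$$\mathcal G_-(s)=\tfrac12\pi^{-2s}\Gamma(s)^2,\qquad\mathcal G_+(s)=(\cos\pi s+\delta\sin\pi s)\,\mathcal G_-(s).$$
Hence, for $W\in C_c^\infty(0,\infty)$ and all $\xi,c>0$,
\begin{equation}\label{mellin}
\int_0^\infty W(y)\B_\pm(2\pi\sqrt{\xi y})\,dy=\frac1{2\pi i}\int_{(c)}\mathcal G_\pm(s)\widetilde W(1-s)\xi^{-s}ds,
\end{equation}
and Stirling's formula gives $\mathcal G_\pm(s)\ll_c(1+|s|)^{2c-1}$ on the line of integration.

\section{Zagier's $L$-series}\label{zagier}
\subsection{Notation and basic properties}
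For $n\in\Z$ let $\rho_q(n)$ be the number of $h\bmod 2q$ with $h^2\equiv n\pmod{4q}$, and set
$$\LL_n(s):=\frac{\zeta(2s)}{\zeta(s)}\sum_{q\ge1}\frac{\rho_q(n)}{q^s},\qquad\lambda(n):=\LL_n(\tfrac12).$$
We recall \cite[Proposition 3]{Za}. The series vanishes for $n\equiv2,3\pmod4$, and $\LL_0(s)=\zeta(2s-1)$. For $n=dk^2$ we have
\begin{equation}\label{Lformula}
\LL_n(s)=L(s,\chi_d)\sum_{b\mid k}\frac{\mu(b)\chi_d(b)}{b^s}\sigma_{1-2s}\Big(\frac kb\Big)=\sum_{\substack{n=Df^2\\D\equiv0,1\,(4)}}f^{1-2s}\sum_{a\ge1}\leg Daa^{-s}.
\end{equation}
For $n\ne0$ the function $|n|^{s/2}\Gamma_{\operatorname{sgn}n}(s)\LL_n(s)$ is invariant under $s\mapsto1-s$, where $\Gamma_+(s)=\pi^{-s/2}\Gamma(\frac s2)$ and $\Gamma_-(s)=\pi^{-s/2}\Gamma(\frac{s+1}2)$. The functions $(s-1)\LL_n(s)$ are entire and grow polynomially in $n$, locally uniformly in $s$. From \eqref{Lformula} and \eqref{second} we get
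\begin{equation}\label{lam}
\lambda(dk^2)\ll k^\eps|L(\tfrac12,\chi_d)|,\qquad\sum_{|n|\le N}|\lambda(n)|^2\ll N^{1+\eps}.
\end{equation}

\begin{lemma}\label{sieve}
We have
$$S(X)=\sum_{\ell,m}\frac{\alpha(\ell,m)}{\sqrt\ell}\sum_{0<\delta n\le X/(\ell m)^2}\lambda(n)\leg n\ell.$$
\end{lemma}
\begin{proof}
Fix $d$. By \eqref{Lformula}, for large $\Re s$,
$$\sum_{k\ge1}\lambda(dk^2)\leg{dk^2}\ell k^{-s}=L(\tfrac12,\chi_d)\chi_d(\ell)\prod_{p\nmid\ell}\frac{1-\chi_d(p)p^{-1/2-s}}{(1-p^{-s})^2}.$$
Multiply by $\ell^{-1/2-s}\sum_m\alpha(\ell,m)m^{-s}$ and sum over $\ell$. Every Euler factor becomes $1$. Thus the terms with a given value of $k\ell m$ add up to $L(1/2,\chi_d)$ if that value is $1$, and to $0$ otherwise.
\end{proof}

\subsection{An automorphic distribution}
For $j\in\{0,1\}$ and a rational $r$ with denominator $q=q(r)$, put
$$v_j(r):=q^{-1/2}\sum_{\substack{h\bmod2q\\h\equiv j\,(2)}}e(rh^2/4),$$
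and let $v(r)$ be the column vector with entries $v_0(r),v_1(r)$. Let $\iota(x)=1$ for $x>0$ and $\iota(x)=i$ for $x<0$.

\begin{lemma}\label{gauss}
For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\Z)$ with $c>0$, there is a unitary matrix $U_\gamma$ such that
$$v(\gamma r)=\iota(cr+d)U_\gamma v(r)\quad(r\ne-d/c),\qquad v(a/c)=(1+i)U_\gamma\left(\begin{smallmatrix}1\\0\end{smallmatrix}\right).$$
In particular $|v(r)|^2=2$ for all $r$.
\end{lemma}
\begin{proof}
The vector $\theta$ with entries $\sum_{h\equiv j\,(2)}e(h^2\tau/4)$ satisfies $\theta(\gamma\tau)=(c\tau+d)^{1/2}U_\gamma\theta(\tau)$ with $U_\gamma$ unitary, as one checks on the generators of $\mathrm{SL}_2(\Z)$. By Poisson summation,
$$\theta(r+w)=\big(q(r)^{-1/2}v(r)+o(1)\big)(-2iw)^{-1/2}$$
as $w\to0$ non-tangentially. For the first identity, let $\tau=r+iy$ with $y\to0$ and use $q(\gamma r)=q(r)|cr+d|$. For the second, let $\tau\to i\infty$ and use $\gamma\tau=a/c-1/(c(c\tau+d))$.
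\end{proof}

Let $n\equiv j\pmod4$. Detecting the congruence by additive characters gives $\rho_q(n)=\sum_{c\mid q}\upsilon_c(n)$, where
$$\upsilon_c(n)=c^{-1/2}\sideset{}{^*}\sum_{a\bmod c}v_j(a/c)e(-an/4c).$$
Hence $\LL_n(s)=\zeta(2s)\sum_c\upsilon_c(n)c^{-s}$. Comparing coefficients of squarefree index with \eqref{Lformula}, we find
\begin{equation}\label{twist}
\leg n\ell=\ell^{-1/2}\sideset{}{^*}\sum_{a\bmod\ell}v_j(a/\ell)e(-an/4\ell)\qquad(n\equiv j\bmod4).
\end{equation}

Let $\phi$ be smooth with $\phi^{(k)}(x)\ll_k(1+|x|)^{-2}$ for all $k\ge 0$. Define the vector $\D_s(\phi)$ by its entries
$$\D_{s,j}(\phi):=\sum_{n\equiv j\,(4)}\LL_n(s)\check\phi(n/4)\qquad(j=0,1),$$
and write $\D=\D_{1/2}$. Since $v_j(r+1)=e(j/4)v_j(r)$, Poisson summation in $n$ gives
$$\D_s(\phi)=\zeta(2s)\sum_{r\in\mathbb Q}q(r)^{-s-1/2}v(r)\phi(r)\qquad(\Re s>3/2).$$
We replace $r$ by $\gamma r$ and apply Lemma \ref{gauss}. For Schwartz $\phi$ and $\Re s>3/2$ this gives
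\begin{equation}\label{cov}
\D_s(\phi)=\frac{\zeta(2s)}{c^{s+1/2}}\,v\Big(\frac ac\Big)\phi\Big(\frac ac\Big)+U_\gamma\D_s(\phi|_s\gamma),\qquad(\phi|_s\gamma)(u):=\frac{\iota(cu+d)\phi(\gamma u)}{|cu+d|^{s+1/2}}.
\end{equation}
We abbreviate $\phi|_{1/2}\gamma$ to $\phi|\gamma$.

\begin{proposition}\label{dist}
\begin{enumerate}
\item If $\phi\in C_c^\infty(\R)$ vanishes near $a/c$, then $\D(\phi)=U_\gamma\D(\phi|\gamma)$.
\item Let $N\ge1$ and let $\Phi\in C_c^\infty(\R)$ satisfy $\|\Phi^{(k)}\|_1\ll_kX^{O(1)}N^k$ for all $k$. Then
$$|\D(\Phi)|\lesssim N\|\Phi\|_1,\qquad|\D(\Phi)|^2\lesssim N\sum_{h\in4\Z}\int_\R\Phi(u+h)\overline{\Phi(u)}\,du.$$
\end{enumerate}
\end{proposition}
\begin{proof}
In (1), $\phi|_s\gamma$ has compact support, so both sides of \eqref{cov} continue analytically to $s=1/2$. In (2), the terms with $|n|>NX^\eps$ are negligible. For the others use \eqref{lam}, together with Cauchy's inequality and Parseval's identity on $\R/4\Z$.
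\end{proof}

\section{A summation formula for twisted central values}\label{sumsec}
We can now prove the summation formula. Let $c_\ell(n)=\sum_{b\mid(\ell,n)}b\,\mu(\ell/b)$ be the Ramanujan sum.

\begin{theorem}\label{vor}
There is a constant $\kappa=\kappa(\delta)$ such that the functional
\begin{equation}\label{Delta}
\Delta_\ell(W):=\sum_{\delta n>0}\lambda(n)\leg n\ell W(\delta n)-\frac{\varphi(\ell)}{4\ell^{3/2}}\int_0^\infty W(y)\Big(\log\frac y{\ell^2}+\kappa\Big)dy
\end{equation}
satisfies, for all squarefree $\ell$ and all $W\in C_c^\infty(0,\infty)$,
$$\Delta_\ell(W)=\ell^{-3/2}\sum_{n\ne0}\lambda(4n)c_\ell(n)\int_0^\infty W(y)\,\B_{\operatorname{sgn}(\delta n)}\Big(\frac{2\pi\sqrt{|n|y}}\ell\Big)dy.$$
\end{theorem}
\begin{proof}
Put $\phi(x)=\frac14\int W(y)e(-\delta xy/4)\,dy$, so that $\check\phi(n/4)=W(\delta n)$, and let $\Re s>3/2$. By the complex conjugate of \eqref{twist},
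$$\sum_n\LL_n(s)\leg n\ell W(\delta n)=\ell^{-1/2}\sideset{}{^*}\sum_{a\bmod\ell}\overline{v(a/\ell)}^{\,T}\D_s\big(\phi(\cdot-a/\ell)\big).$$
Apply \eqref{cov} with $c=\ell$. By Lemma \ref{gauss}, $\overline{v(a/\ell)}^{\,T}U_\gamma=(1-i,0)$. The transformed test function is $\Phi(u+d/\ell)$, where $ad\equiv1\pmod\ell$ and
$$\Phi(u)=\iota(u)|\ell u|^{-s-1/2}\phi\big(-1/(\ell^2u)\big).$$
Summing over $a$, we obtain
\begin{equation}\label{pre}
\sum_n\LL_n(s)\leg n\ell W(\delta n)=\frac{2\zeta(2s)\varphi(\ell)}{\ell^{s+1}}\phi(0)+\frac{1-i}{\sqrt\ell}\sum_{n\in\Z}\LL_{4n}(s)c_\ell(n)\check\Phi(n).
\end{equation}
The function $\Phi$ is smooth, and $\Phi^{(k)}(u)\ll|u|^{-\Re s-1/2-k}$. Repeated integration by parts therefore continues the sum over $n\ne0$ analytically to all $s\ne1$.

For $n=0$ we have $\check\Phi(0)=\ell^{s-3/2}\int\iota(-x)|x|^{s-3/2}\phi(x)\,dx$. By homogeneity, the integral is $\int W(y)y^{1/2-s}dy$ times a meromorphic function of $s$ that is independent of $W$. So the first term of \eqref{pre} and the term $n=0$ add up to
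$$\frac{\varphi(\ell)}{\ell^{3/2}}\int_0^\infty W(y)\Big(\tfrac12\zeta(2s)\ell^{1/2-s}+h(s)(y/\ell)^{1/2-s}\Big)dy,$$
where $h$ is meromorphic and depends only on $\delta$. All other terms are regular at $s=1/2$, so $h$ has a simple pole there with residue $-1/4$. The limit as $s\to1/2$ is the main term in \eqref{Delta}.

Finally, at $s=1/2$ and for $n\ne0$,
$$(1-i)\check\Phi(n)=\frac1{2\ell}\int_0^\infty W(y)(\Re I+\Im I)\,dy,\qquad I=\int_0^\infty e\Big(nu+\frac{\delta y}{4\ell^2u}\Big)\frac{du}u.$$
The interchange is allowed because $I$ converges uniformly on the support of $W$. Put $x=2\pi\sqrt{|n|y}/\ell$. Then $I=\pi(i\delta J_0(x)-Y_0(x))$ if $\delta n>0$, and $I=2K_0(x)$ if $\delta n<0$.
\end{proof}

\subsection{Mean value estimates}
Let $L,T,z\ge1$. We set
$$Z_\ell(t):=z^{-1/2}\Delta_\ell\big(y\mapsto V(y/z)y^{-it}\big),\qquad\langle A\rangle:=\frac1{LT}\sum_{\ell\sim L}\int_{1+|t|\sim T}A_\ell(t)\,dt.$$

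\begin{proposition}\label{mean}
For $1+|t|\sim T$ we have $L^{-1}\sum_{\ell\sim L}|Z_\ell(t)|\lesssim T\sqrt{L/z}$. Moreover,
$$\langle|Z|^2\rangle\lesssim\Lambda^2:=\max\Big\{1,\ \min\Big(\frac zT,\ \frac{LT}z,\ \frac T{\sqrt z}\Big)\Big\}.$$
\end{proposition}
\begin{proof}
The integral in \eqref{Delta} contributes $\lesssim(z/L)^{1/2}T^{-1}$ to $Z_\ell(t)$. Applying \eqref{LS} or \eqref{MVT} to the sum, and using \eqref{lam}, we get
\begin{equation}\label{direct}
\langle|Z|^2\rangle\lesssim1+z/\max(L,T).
\end{equation}

Next apply Theorem \ref{vor} and \eqref{mellin}. Open the Ramanujan sum, write the dual variable as $\pm bn$ with $b\mid\ell$, and insert the weights $V(n/N)$ for $N=1,2,4,\dots$. Taking $c$ large shows that only $bN\lesssim L^2T^2/z$ matters. Taking $c=1/2$ in the remaining terms gives
$$Z_\ell(t)\ll_A\sum_{\pm,N}\sum_{b\mid\ell}\sqrt{\frac b\ell}\int_\R\frac{|D_b(\tau)|\,d\tau}{(1+|\tau+t|)^A},\qquad D_b(\tau):=\sum_n\frac{\lambda(\pm4bn)}{n^{1/2+i\tau}}V\Big(\frac nN\Big).$$
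We may fix the sign and $N$, and restrict to $b\sim B$, where $B\le2L$ and $BN\lesssim L^2T^2/z$. Each $b$ divides $O(L/B)$ values of $\ell$, and $\sum_{b\sim B}\sum_{n\le2N}|\lambda(\pm4bn)|^2\lesssim BN$. Estimating trivially, the mean of $|Z_\ell(t)|$ over $\ell$ is $\lesssim(BN/L)^{1/2}$. This is the first assertion.

The contribution to $\langle|Z|^2\rangle$ is $\lesssim\mathcal J/(LT)$, where
$$\mathcal J:=\sum_{b\sim B}\mu^2(b)\int|D_b(\tau)|^2d\tau$$
and $\tau$ runs over the points within $X^\eps$ of the range of $t$. By \eqref{MVT} we have $\mathcal J\lesssim B(T+N)$, so $\langle|Z|^2\rangle\lesssim1+LT/z$. If $T\le X^{2\eps}$, this and \eqref{direct} finish the proof, because $\min(z/L,LT/z)\le T^{1/2}$. Otherwise $|\tau|\asymp T>X^{2\eps}$, and it remains to show that
\begin{equation}\label{Jbound}
\mathcal J\lesssim T\big(B+\sqrt{BN}\big).
\end{equation}

The functional equation gives, for $\pm k>0$,
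$$\lambda(k)=\frac1{\pi i}\int_{(2)}(1-4w^2)\frac{\Gamma_\pm(\frac12+w)}{\Gamma_\pm(\frac12)}|k|^{w/2}\LL_k(\tfrac12+w)\frac{dw}w.$$
Take $k=\pm4bn$ and insert the last expression in \eqref{Lformula}. Terms with $af^2>X^\eps\sqrt{BN}$ are negligible. In the others we move to $\Re w=1/\log X$ and truncate at $|\Im w|\le X^\eps$.

Fix $w$, $f$, the number $b_0=(b,2f)$, and the class modulo $4$ of $b_1=b/b_0$. Since $b$ is squarefree, $(b_1,2f)=1$. Thus $f^2\mid4bn$ exactly when $n=n_0n_1$, where $n_0=f^2/(f^2,4b_0)$. In that case $D=\pm hb_1n_1$ with $h=4b_0n_0/f^2$, and the condition $D\equiv0,1\pmod4$ restricts $n_1$ to certain classes modulo $4$. Up to a bounded factor, these terms contribute to $D_b(\tau)$ the amount
\begin{equation}\label{piece}
n_0^{-1/2}\sum_{a\le X^\eps\sqrt{BN}/f^2}\leg{\pm hb_1}a\frac{S_a(\tau)}{a^{1/2+w}},\qquad S_a(\tau):=\sum_{n_1}\leg{n_1}a\frac{V(n_0n_1/N)}{n_1^{1/2+i\tau-w/2}},
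\end{equation}
with $n_1$ running over those classes.

Let $a_0$ be the odd squarefree part of $a$. After removing a factor $2$ or $4$ from $n_1$ in the even classes, we may detect the class of $n_1$ by real characters modulo $4$. Mellin inversion then gives
$$S_a(\tau)\lesssim\sum_{|d|\in\{a_0,4a_0,8a_0\}}\int_{|y-\tau|\le2X^\eps}|L(\tfrac12+iy,\chi_d)|\,dy=:\beta(a_0,\tau).$$
The pole for $d=1$ contributes a negligible amount, since $|\tau|\gg X^{2\eps}$. Now apply \eqref{LS} to the sum over $b_1$, and then \eqref{second}. The square of the modulus of \eqref{piece}, summed over $b_1$ and integrated over $\tau$, is
$$\lesssim\frac1{n_0}\Big(\frac B{b_0}+\frac{\sqrt{BN}}{f^2}\Big)\sum_{a_0}\frac1{a_0}\int\beta(a_0,\tau)^2d\tau\lesssim\frac{T(B+\sqrt{BN})}{f^2},$$
because $n_0\ge f^2/(4b_0)$. Minkowski's inequality over $f$, $b_0$ and $w$ proves \eqref{Jbound}.
\end{proof}

\section{Passing to a sharp cutoff}\label{sharp}
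In this section we estimate one dyadic block of the sum in Lemma \ref{sieve}. Let $L,M,z\ge1$, put $Y=zL^2M^2$, and assume $Y\ll X$. Write $\alpha_M(\ell,m)=\alpha(\ell,m)V(m/M)$. For a piecewise smooth function $\Omega$, use \eqref{Delta} to define
$$\E(\Omega):=\sum_{\ell\sim L}\sum_m\frac{\alpha_M(\ell,m)}{\sqrt\ell}\,\Delta_\ell\Big(y\mapsto V\Big(\frac yz\Big)\Omega\Big(\frac{y\ell^2m^2}Y\Big)\Big).$$
Only the values of $\Omega$ on $[1/8,32]$ matter. We want to bound $\E(\mathbf 1_{(0,X/Y]})$.

Fix $\Omega_0\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/8,32]$, and a smooth decreasing $\varrho$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
$$\Omega_X(u):=\Omega_0(u)\varrho\Big(F\Big(u-\frac XY\Big)\Big),\qquad F:=\begin{cases}Y^{3/4}/(L^2M)&\text{if }L\le Y^{1/4},\\ z^{1/2}&\text{if }L>Y^{1/4},\end{cases}\qquad K:=\frac zF.$$
Then $F\ge1$, and $K=Y^{1/4}/M$ in the first case. We write
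$$\E(\mathbf 1_{(0,X/Y]})=\E(\Omega_X)+\E^{\mathrm{sh}}.$$
In the short part $\E^{\mathrm{sh}}$, the pair $(\ell,m)$ carries a weight $w_k(y)$ that depends only on $k=\ell m$. It has total variation $O(1)$ and is supported where $y\asymp z$ and $X<yk^2\le X+Y/F$. Hence
\begin{equation}\label{support}
\text{the support of $w_k$ has diameter $O(K)$,}\qquad\#\{k:w_k(y)\ne0\}\ll1+LM/F.
\end{equation}
In particular, the integrals in \eqref{Delta} contribute $\lesssim MK$ to $\E^{\mathrm{sh}}$.

\subsection{Small sieve variables}
\begin{proposition}\label{smooth}
If $LM\le Y^{1/4}$, then $\E(\Omega_X)\lesssim Y^{3/8}$.
\end{proposition}
\begin{proof}
Apply Theorem \ref{vor}, consider the terms with $|n|\sim N$, and put $T=\sqrt{Nz}/L\ge1$. Substitute $y=uY/(\ell m)^2$ and use \eqref{asym}. Repeated integration by parts shows that only $T\lesssim F$ matters. Since $\int(|\Omega_X|+|\Omega_X'|)\ll1$, a single integration by parts reduces us to bounding, for fixed $u\asymp1$,
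$$\mathcal S:=\frac z{L^2T^{3/2}}\sum_{\ell\sim L}\sum_{b\mid\ell}b\sum_{\substack{n\sim N\\b\mid n}}|\lambda(\pm4n)|\,\bigg|\sum_{m\asymp M}\beta_{\ell,m}(n)e\Big(\frac{\sqrt{nuY}}{\ell^2m}\Big)\bigg|,$$
where $\beta_{\ell,m}\lesssim1$ and $\beta_{\ell,m}'\lesssim1/N$. By \eqref{lam},
\begin{equation}\label{first}
\sum_{\ell\sim L}\sum_{b\mid\ell}b\sum_{n\sim N,\ b\mid n}\big(1+|\lambda(\pm4n)|^2\big)\lesssim LN.
\end{equation}
Thus trivially $\mathcal S\lesssim LMT^{1/2}$, which suffices unless $G:=L^2M^2TY^{-3/4}>1$.

In that case $G\lesssim M$ and $T/G\ge Y^{1/4}\ge M$. Split the range of $m$ into intervals of length $G$ and apply Cauchy's inequality with \eqref{first}. Two values of $m$ at distance $h\ge1$ give a phase of size $Th/M$. By \eqref{vdc} and partial summation, $b$ times the corresponding sum over $n$ is $\lesssim L(Th/M)^{1/2}+N(Th/M)^{-1/2}$. The second terms sum to $O(N)$ over $h\le G$, since $T\ge MG$. Therefore
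$$\mathcal S^2\lesssim\frac{z^2}{L^4T^3}\cdot LN\cdot LM^2\Big(\frac NG+L\sqrt{\frac{TG}M}\Big)=\frac{L^2M^2T}G+LM^2z\sqrt{\frac G{MT}}.$$
The right-hand side equals $Y^{3/4}+Y^{5/8}M^{1/2}\ll Y^{3/4}$.
\end{proof}

The next result is the main step of the paper.

\begin{proposition}\label{farey}
If $LM\le Y^{1/4}$, then $\E^{\mathrm{sh}}\lesssim Y^{3/8}$.
\end{proposition}
\begin{proof}
Put $P=K/L\ge1$. We have
\begin{equation}\label{params}
LMP=Y^{1/4},\qquad z=P^2Y^{1/2},\qquad K\le\sqrt z,\qquad F\ge LM.
\end{equation}
Define the $4$-periodic functions
$$\phi_{\ell,m}(x):=\ell^{-1/2}\sum_{n\equiv0,1\,(4)}\leg n\ell w_{\ell m}(\delta n)e(-nx/4),\qquad\phi:=\sum_{\ell\sim L}\sum_m\alpha_M(\ell,m)\phi_{\ell,m}.$$
Writing $\phi(x)=\sum_nW(n)e(-nx/4)$, we must bound $\Sigma:=\sum_n\lambda(n)W(n)$. Let
$$\Psi_\ell(x):=\min(P,\|\ell x\|^{-1}),$$
where $\|\cdot\|$ is the distance to the nearest integer.

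\textbf{Claim 1:} We have $\int_0^4|\phi|^2\lesssim Y^{1/4}$ and $\phi_{\ell,m}\lesssim\Psi_\ell$.

By \eqref{support}, $W(n)\lesssim L^{-1/2}$, and $W$ is supported on $O(LMK)$ integers. Parseval's identity gives the first bound. By \eqref{twist} and partial summation,
$$\phi_{\ell,m}(x)\ll\frac1\ell\sum_{a\bmod\ell}\min\big(K,\|x+a/\ell\|^{-1}\big)\ll\Psi_\ell(x)+\log2\ell.$$
This gives the second bound, as $\Psi_\ell\ge1$.

\textbf{Claim 2:} For $C\ge1$ and real $\beta_1,\beta_2\ll1$,
$$\sum_{c\sim C}\ \sum_{\substack{a,d\bmod c\\ad\equiv1\,(c)}}\Psi_{\ell_1}\Big(\frac{a+\beta_1}c\Big)\Psi_{\ell_2}\Big(\frac{d+\beta_2}c\Big)\lesssim(\ell_1,\ell_2)(C^2+CP^2).$$

Choose $a_1\equiv\ell_1a$ and $a_2\equiv\ell_2d\pmod c$ with $|a_i+\ell_i\beta_i|\le c/2$. Then $c\mid a_1a_2-\ell_1\ell_2$. The triple $(c,a_1,a_2)$ determines $a$ modulo $c/(c,\ell_1)$, and $d$, hence $a$, modulo $c/(c,\ell_2)$. So it arises at most $(\ell_1,\ell_2)$ times. The $i$th factor of the summand is at most $\min(P,2C/|a_i+\ell_i\beta_i|)$, whose sum over $a_i$ is $\lesssim P+C$. If $a_1a_2\ne\ell_1\ell_2$, there are $\lesssim1$ choices for $c$, and such triples contribute $\lesssim(P+C)^2$. There are $\lesssim1$ pairs with $a_1a_2=\ell_1\ell_2$, and they contribute $\lesssim CP^2$. This proves the claim.

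We now make the Farey dissection. Fix a smooth $0\le\psi\le1$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. For reduced fractions $r=p/q$ with $1\le q\le P$, put
$$\omega_r(x):=\psi(P(qx-p))\Big/\sum_{p'/q'}\psi(P(q'x-p')).$$
The denominator is at least $1$ by Dirichlet's theorem. It has $O(1)$ nonzero terms, as these correspond to primitive vectors in a convex set of area $4$ containing the origin. Thus $\omega_r^{(j)}\ll_jP^{2j}$. From now on $0\le r<4$. The translates of $\sum_r\omega_r$ by $4\Z$ add up to $1$, so $4\Sigma$ is the sum of the two entries of $\sum_r\D(\phi\omega_r)$.

Let $R$ run over the numbers $2^iP\le z/P$ with $i\ge0$, and let $R_0$ be the largest. Then $\omega_r=\omega_r^\flat+\sum_R\omega_{r,R}$, where
$$\omega_r^\flat:=\omega_r\,\psi(R_0(qx-p)),\qquad\omega_{r,R}:=\omega_r\,\big(\psi(R(qx-p)/2)-\psi(R(qx-p))\big).$$
On the support of $\omega_{r,R}$ we have $1/R\le|qx-p|\le4/R$, and $\omega_{r,R}^{(j)}\ll_j(PR)^j$. Choose $\gamma_r\in\mathrm{SL}_2(\Z)$ with first column $(p,q)^T$, and put $\Phi_{r,R}=(\phi\omega_{r,R})|\gamma_r$. Proposition \ref{dist}(1) gives
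$$\D(\phi\omega_{r,R})=U_{\gamma_r}\D(\Phi_{r,R}).$$
On the support of $\Phi_{r,R}$, all derivatives of $u\mapsto\gamma_ru$ are $O(R^{-2})$. The frequencies of $\phi$ are $O(z)$, and $PR\le z$. Hence Proposition \ref{dist}(2) applies to $\Phi_{r,R}$ with $N=1+z/R^2$. It applies to $\phi\sum_r\omega_r^\flat$ with $N=z$.

\textbf{Claim 3:} The functions $\omega_r^\flat$, and the $\omega_{r,R}$ with $R>\sqrt z$, contribute $\lesssim Y^{3/8}$ to $\Sigma$.

On their supports $|x-r|\le4/\sqrt z\le4/K$, so $\Psi_\ell(x)\ll\Psi_\ell(r)$. By Claim 1, $\phi(x)\lesssim A_r:=M\sum_{\ell\sim L}\Psi_\ell(r)$ there. For fixed $q$, the sum $\sum_p\Psi_\ell(p/q)^2$ is $O(q^2)$ if $q\nmid\ell$, and $O(qP^2)$ if $q\mid\ell$. Cauchy's inequality now gives
$$\sum_r\frac{A_r^2}{q(r)}\lesssim(LMP)^2=Y^{1/2}.$$
We have $\|\Phi_{r,R}\|_1=\int|\phi\omega_{r,R}|\,|qx-p|^{-1}dx\lesssim A_r/q$, and $\sum_r1/q(r)\ll P$. So the terms with $R>\sqrt z$ contribute $\lesssim(PY^{1/2})^{1/2}\le Y^{3/8}$. Also
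$$\Big|\D\Big(\phi\sum_r\omega_r^\flat\Big)\Big|^2\lesssim z\sum_r\frac{A_r^2}{q(r)R_0}\lesssim PY^{1/2}\le Y^{3/4}.$$

\textbf{Claim 4:} Each $R\le\sqrt z$ contributes $\lesssim Y^{3/8}$ to $\Sigma$.

Apply Proposition \ref{dist}(2) to the four functions $\sum_r(U_{\gamma_r})_{jj'}\Phi_{r,R}$ and expand the product. In the term indexed by $(r_1,r,h)$, substitute $x=\gamma_ru$ and put
$$g=\pm\gamma_{r_1}\begin{pmatrix}1&h\\0&1\end{pmatrix}\gamma_r^{-1}=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad c\ge0.$$
The pair $(g,r)$ determines $r_1=gr$ and $h$. Thus the square of the contribution is
\begin{equation}\label{gram}
\lesssim\frac z{R^2}\sum_g\sum_r\bigg|\int_\R(\phi\,\omega^*_{gr})(gx)\,\overline{(\phi\,\omega^*_r)(x)}\,\frac{dx}{|cx+d|}\bigg|.
\end{equation}
Here $\omega_r^*$ is $\omega_{r,R}$ times a factor $1$ or $i$ that is constant on each side of $r$, and $\omega_{gr}^*=0$ if $gr$ is not one of our fractions. If $gr=p_1/q_1$, then
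$$|q_1gx-p_1|=\frac{|qx-p|}{|cx+d|},\qquad q_1=|q(cx+d)-c(qx-p)|.$$
So on the support of the integrand we have $x,gx\ll1$, $|cx+d|\asymp1$ and $c\ll PR$.

There are $O(1)$ relevant $g$ with $c=0$. By Claim 1 they contribute $\lesssim zP^{-2}Y^{1/4}=Y^{3/4}$ to \eqref{gram}.

For $c\ge1$, expand the two copies of $\phi$ and consider the indices $(\ell_1,m_1)$ and $(\ell_2,m_2)$. Let $z_i\asymp z$ be a point of the support of $w_{\ell_im_i}$. Then $\phi_{\ell_i,m_i}(x)$ is $e(-\delta z_ix/4)$ times a trigonometric polynomial with frequencies $O(K)$. Substitute $t=cx+d$, so that $x=(t-d)/c$ and $gx=(a-1/t)/c$. The integrand becomes
$$e\Big(\frac\delta{4c}\Big(\frac{z_1}t+z_2t\Big)\Big)$$
times a function supported in $|t|\asymp1$ whose $j$th derivative is $\ll_jX^{O(1)}((K+PR)/c)^j$. The derivative of the phase has size $(z/c)\big||t|-t_0\big|$, where $t_0=\sqrt{z_1/z_2}$, and its higher derivatives are $O(z/c)$.

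Put $\eta=(PR/z)^{1/2}$. By \eqref{params}, both $(K+PR)/z$ and $(c/z)^{1/2}$ are $O(\eta)$. After a smooth subdivision, each integration by parts therefore saves a factor $X^{\eps}$ in the region $\big||t|-t_0\big|\ge X^\eps\eta$, and this region is negligible. In the remaining region we take absolute values and use Claim 1 and $\sum_r|\omega_r^*|\le1$. For each $c$, the entries $a$ and $d$ are $O(c)$ and determine $g$. By Claim 2, the sum over $g$ and $r$ is
$$\lesssim\eta\sup_{|t|\asymp1}\sum_{c\ll PR}\frac1c\sum_{\substack{a,d\bmod c\\ad\equiv1\,(c)}}\Psi_{\ell_1}\Big(\frac{a-1/t}c\Big)\Psi_{\ell_2}\Big(\frac{d-t}c\Big)\lesssim(\ell_1,\ell_2)\,\eta PR.$$
Since $\sum_{\ell_1,\ell_2\sim L}(\ell_1,\ell_2)\lesssim L^2$, the terms with $c\ge1$ contribute to \eqref{gram}
$$\lesssim\frac z{R^2}(LM)^2\frac{(PR)^{3/2}}{z^{1/2}}\le(LM)^2z^{1/2}P=Y^{3/4}.$$
This proves Claim 4, and Claims 3 and 4 give the proposition.
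\end{proof}

\subsection{Large sieve variables}
In the remaining range, no cancellation is needed in the short part.

\begin{lemma}\label{trivial}
If $LM>Y^{1/4}$, then $\E^{\mathrm{sh}}\lesssim Y^{3/8}$.
\end{lemma}
\begin{proof}
We use \eqref{support} and \eqref{lam}. If $F\le LM$, each $n$ occurs $\lesssim LM/F$ times, so the sums over $n$ contribute $\lesssim L^{1/2}MK$. If $F>LM$, each $n$ occurs $\lesssim1$ times and $O(LM(1+K))$ integers occur, so Cauchy's inequality gives $\lesssim(zM(1+K))^{1/2}$. Hence
$$\E^{\mathrm{sh}}\lesssim L^{1/2}MK+(zM)^{1/2}+(zMK)^{1/2}.$$
Here $zM=Y/(L^2M)\le Y^{3/4}$. If $L\le Y^{1/4}$, then $MK=Y^{1/4}$ and $z\le Y^{1/2}$. If $L>Y^{1/4}$, then $MK=Y^{1/2}/L$ and $z\le Y/L^2$. In both cases every term is at most $Y^{3/8}$.
\end{proof}

For the smooth part, Mellin inversion gives
\begin{equation}\label{perron}
\E(\Omega)=\frac{z^{1/2}M}{2\pi}\int_\R\widetilde\Omega(it)Y^{it}\sum_{\ell\sim L}\ell^{-1/2-2it}Z_\ell(t)\M_\ell(t)\,dt
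\end{equation}
for $\Omega\in C_c^\infty(0,\infty)$. Since $\widetilde\Omega_X(it)\ll_A(1+|t|)^{-1}(1+|t|/F)^{-A}$, we obtain
\begin{equation}\label{Idef}
\E(\Omega_X)\lesssim\max_{1\le T\le FX^\eps}I(T),\qquad I(T):=(Y/L)^{1/2}\langle|Z\M|\rangle.
\end{equation}

\begin{proposition}\label{large}
If $LM>Y^{1/4}$ and $1\le T\lesssim F$, then
$$I(T)\lesssim Y^{3/8}+\min\big((Y/T)^{1/2},\,Y^{\Theta/2}\big).$$
\end{proposition}
\begin{proof}
By \eqref{MVT}, $\langle|\M|^2\rangle\lesssim M^{-1}+T^{-1}$. Proposition \ref{mean} therefore gives
$$I(T)\lesssim(Y/L)^{1/2}\Lambda\,(M^{-1/2}+T^{-1/2}).$$
If $L>Y^{1/4}$, then $T\lesssim\sqrt z$, so $\Lambda\lesssim1$ and $I(T)\lesssim Y^{3/8}$. Suppose that $L\le Y^{1/4}$. Since $\Lambda^2\le1+LT/z$, the term with $M^{-1/2}$ is $\lesssim(Y/LM)^{1/2}+L(MF)^{1/2}\ll Y^{3/8}$. Thus
$$I(T)\lesssim Y^{3/8}+(Y/G)^{1/2},\qquad G:=LT/\Lambda^2.$$
The product of $z/T$ and $LT/z$ is $L$, so $\Lambda^4\le L$ and $G\ge T$. This proves the bound with $(Y/T)^{1/2}$. For the other bound we may assume $1\le G\le Y^{1/4}$.

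Let $I_\sigma$ be the contribution to $I(T)$ of the set $\mathcal T_\sigma$ of Lemma \ref{moebius}, and write $\nu=\nu(\sigma)$. We use both parts of Proposition \ref{mean} and substitute $M=Y^{1/2}L^{-1}z^{-1/2}$. This gives
\begin{equation}\label{Isig}
I_\sigma\lesssim Y^{\sigma/2}L^{1/2-\sigma}z^{(1-\sigma)/2}\min\Big(\Lambda T^{-\nu/2},\ T^{1-\nu}\sqrt{L/z}\Big).
\end{equation}
Replace the minimum by the geometric mean with weights $\sigma$ and $1-\sigma$. Since $\nu(2-\sigma)=2\sigma-1$, we get
\begin{equation}\label{Isig2}
I_\sigma\lesssim Y^{\sigma/2}\Lambda^\sigma L^{1-3\sigma/2}T^{3/2-2\sigma}.
\end{equation}
If $\sigma\ge4/5$, this is at most $Y^{\sigma/2}$, because $\Lambda^4\le L$. For $\sigma<4/5$ we claim that
\begin{equation}\label{goal}
I_\sigma\lesssim Y^{\sigma/2}G^{3/2-2\sigma}.
\end{equation}
If $\Lambda=1$, then $G=LT$ and this follows from \eqref{Isig2}. If $\Lambda>1$, insert $L=G\Lambda^2/T$ in the first bound of \eqref{Isig} to get
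$$I_\sigma\lesssim Y^{\sigma/2}G^{1/2-\sigma}\big(z^{1/2}\Lambda^2T^{\nu/2}\big)^{1-\sigma}.$$
Here $\nu<1/2$, and
$$\Lambda^4\le\frac{LT}z\Big(\frac zT\Big)^{2/3}\Big(\frac T{\sqrt z}\Big)^{1/3}=\frac{LT^{2/3}}{z^{1/2}}.$$
Hence $z^{1/2}\Lambda^2T^{\nu/2}\le G$, which proves \eqref{goal}. Finally, the right-hand side of \eqref{goal} is at most $Y^{3/8}$ if $\sigma\le3/4$, and at most $Y^{\sigma/2}\le Y^{\Theta/2}$ otherwise.
\end{proof}

\section{Applications}\label{appl}
\subsection{The first moment}
\begin{theorem}\label{main}
For every $\eps>0$, the error term in \eqref{moment} satisfies
$$E(X)\ll_\eps X^{3/8+\eps}+X^{\Theta/2+\eps}.$$
\end{theorem}
\begin{proof}
In Lemma \ref{sieve}, write each inner sum as $\Delta_\ell(\mathbf 1_{(0,X/(\ell m)^2]})$ plus the main term of \eqref{Delta}. The sum of these main terms over all $\ell$ and $m$ converges absolutely. It is a linear combination of $X\log X$ and $X$, and the coefficient of $X\log X$ is
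$$\frac14\sum_{\ell,m}\frac{\alpha(\ell,m)\varphi(\ell)}{\ell^4m^2}=\frac14\prod_p\Big((1-p^{-2})^2+\frac{p-1}{p^4}\Big)=C_1.$$
The remainder is $o(X)$ by the estimates below, so the coefficient of $X$ is $C_2$.

Put $V_0(y)=1-\sum_{i\ge0}V(y/2^i)$, which vanishes for $y\ge1$. Decomposing $\ell$, $m$ and $y$ dyadically, we find
\begin{equation}\label{decomp}
E(X)=E_0(X)+\sum_{L,M,z}\big(\E(\Omega_X)+\E^{\mathrm{sh}}\big).
\end{equation}
Here $L,M,z\ge1$ run over the powers of $2$ with $Y\le16X$ (blocks with $Y>8X$ contribute zero), and
$$E_0(X)=-\frac14\int_0^1V_0(y)\sum_{\ell m\le\sqrt{X/y}}\alpha(\ell,m)\frac{\varphi(\ell)}{\ell^2}\Big(\log\frac y{\ell^2}+\kappa\Big)dy.$$
The first part of Lemma \ref{moebius} gives $E_0(X)\ll\int_0^1(X/y)^{\Theta/2+\eps}dy\ll X^{\Theta/2+\eps}$. There are $O(\log^3X)$ blocks. Those with $LM\le Y^{1/4}$ are covered by Propositions \ref{smooth} and \ref{farey}. The others are covered by Lemma \ref{trivial}, \eqref{Idef} and Proposition \ref{large}.
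\end{proof}

\subsection{Short intervals}
The zeros of $\zeta(s)$ entered only through slowly varying terms, and these nearly cancel in a difference.

\begin{theorem}\label{short}
For $1\le H\le X$ and every $\eps>0$,
$$E(X+H)-E(X)\ll_\eps X^\eps\big(X^{3/8}+H^{1/2}\big).$$
In particular, uniformly for $X^{3/8+\eps}\le H\le X$ as $X\to\infty$,
$$\sum_{X<\delta d\le X+H}L(\tfrac12,\chi_d)=(1+o(1))\,C_1H\log X.$$
\end{theorem}
\begin{proof}
Use \eqref{decomp} at $X$ and at $X+H$, with the same blocks. Estimating trivially,
$$E_0(X+H)-E_0(X)\ll H\sum_{k\ge\sqrt X}k^{-2+\eps}\lesssim HX^{-1/2}\le H^{1/2}.$$
All the short parts, and the smooth parts with $LM\le Y^{1/4}$, are $\lesssim X^{3/8}$. For the other smooth parts apply \eqref{perron} with $\Omega=\Omega_{X+H}-\Omega_X$. This function vanishes unless $Y\asymp X$, and then $\int|\Omega|\ll H/X$. So $\widetilde\Omega(it)\ll\min((1+|t|)^{-1},H/X)$, and the range $|t|>FX^\eps$ is negligible as before. Proposition \ref{large} now gives
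$$\E(\Omega)\lesssim\max_{T\ge1}\ \min\Big(1,\frac{HT}X\Big)\Big(X^{3/8}+\sqrt{\frac XT}\Big)\le X^{3/8}+H^{1/2}.$$
The second assertion follows from the first and \eqref{moment}.
\end{proof}

\end{document}
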